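\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{invariant}[theorem]{Invariant}

\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\del}{\mathrm{del}}
\newcommand{\nxt}{\mathrm{next}}
\newcommand{\settle}{\texttt{settle}}
\newcommand{\relocate}{\texttt{relocate}}
\newcommand{\rebuild}{\texttt{rebuild}}

\begin{document}

\title{Fully Dynamic $f$-Approximate Weighted Set Cover\\ in Near-Linear Update Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
When every element lies in at most $f$ sets, set cover has a linear-time $f$-approximation, and this ratio is believed to be optimal. Under insertions and deletions of elements, the ratio $f$ has been matched only for unit costs, by Assadi and Solomon (ESA'21), with $O(f^2)$ amortized update time. For general costs, the known fast data structures lose a factor $1+\eps$. We remove this loss, with an update time that is near-linear in $f$. Against an oblivious adversary and with at most $n$ elements, we obtain ratio $f$ in expectation with $O(f\log n)$ amortized update time for polynomially bounded costs, and ratio $f$ with high probability with $O(f\log^3 n)$ amortized update time for arbitrary costs. We also maintain a maximal matching in a hypergraph of rank $f$ in $O(f\log n)$ amortized update time, where all previous bounds were at least quadratic in $f$.
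\end{abstract}

\section{Introduction}

An instance of \emph{weighted set cover} consists of a universe of elements and a family $\cS$ of $m$ sets, where each set $S$ has a cost $c(S)\in[1,C]$. A \emph{cover} is a subfamily whose union contains every element, and $\OPT$ denotes the smallest total cost of a cover. We assume that each element lies in at least one and at most $f$ sets; the case $f=2$ is weighted vertex cover. The algorithm of Bar-Yehuda and Even~\cite{BE81} finds a cover of cost at most $f\cdot\OPT$ in linear time. Under the Unique Games Conjecture, no polynomial-time algorithm achieves a smaller constant for any fixed $f\ge 2$~\cite{KR08}.

In the \emph{fully dynamic} problem the sets and their costs are fixed and the universe starts out empty. An \emph{update} either inserts an element, together with the list of sets that contain it, or deletes an element. An element is \emph{live} between its insertion and its deletion, and we are given an upper bound $n$ on the number of elements that are live at once. The task is to keep a cheap cover of the live elements. An insertion can take $\Theta(f)$ words to describe, so the best one can hope for is ratio $f$ with $O(f)$ update time.

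The static algorithm is easy to run dynamically if time is no concern. It assigns dual values to the elements and outputs the \emph{tight} sets, whose cost equals the total value of their elements. Deleting an element of positive value may cause $f$ sets to stop being tight, and we then re-examine all the elements of these sets. This keeps the ratio $f$, but an update can take $\Omega(n)$ time.

A long line of work has produced much faster data structures. The first ones had ratio $O(f^2)$ or $O(f^3)$~\cite{BHI15,GKKP17,BCH17}. Abboud et al.~\cite{AAGPS19} reached $(1+\eps)f$. For weighted instances this ratio is now known with amortized update time $O(f\log(Cn)/\eps^2)$~\cite{BHN19}, $O(f^2/\eps^3+f\log C/\eps^2)$~\cite{BHNW21} and $O(f(\log^* f+\log C)/\eps^3)$~\cite{BSZ25}, and with worst-case update time $O(f\log n/\eps^2)$~\cite{SUZ24}. These data structures postpone their reaction to deletions, and pay for the delay with the factor $1+\eps$. Assadi and Solomon avoided this factor for unit costs. They view the sets as the vertices of a hypergraph and the elements as its hyperedges. The vertices of any maximal matching then form an $f$-approximate cover.

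\begin{theorem}[\cite{AS21}]\label{th:old}
A maximal matching in a dynamic hypergraph of rank $f$, and hence an $f$-approximate set cover for unit costs, can be maintained by a randomized data structure with $O(f^2)$ amortized update time.
\end{theorem}

This leaves two questions. Can the ratio $f$ be achieved efficiently when the sets have costs? And can it be achieved in time near-linear in $f$? We answer both affirmatively. Like Theorem~\ref{th:old}, our results assume an \emph{oblivious} adversary: the update sequence does not depend on our random choices. ``With high probability'' means with probability at least $1-n^{-a}$ for any desired constant $a$.

\begin{theorem}\label{thr:main}
There is a randomized data structure that explicitly maintains a cover whose expected cost after each update is at most $f\cdot\OPT$. After $O(m+\log n)$ preprocessing time, it handles any $t$ updates in expected time $O(t\cdot(f\log n+\log C))$. The same bound holds with high probability if $t\ge n\log n$. The term $\log C$ can be replaced by $\log^2 n$.
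\end{theorem}

Repetition and Markov's inequality would turn this expectation into a guarantee of $(1+\eps)f$ only. A separate argument gives the ratio $f$ itself.

\begin{theorem}\label{thr:whp}
There is a randomized data structure that maintains a cover whose cost, after any fixed update, is at most $f\cdot\OPT$ with high probability. Its expected amortized update time is $O(f\log^3 n)$ for arbitrary costs, after $O(m\log m+m\log^3 n)$ preprocessing time. The cover is maintained implicitly: membership can be tested in $O(1)$ time, and the cover can be listed in time $O(\log n)$ plus its size.
\end{theorem}

For unit costs the guarantee holds with certainty.

\begin{theorem}\label{thr:matching}
There is a randomized data structure that explicitly maintains a maximal matching in a dynamic hypergraph of rank $f$ with at most $n$ hyperedges. It handles any $t$ updates in time $O(t\cdot f\log n)$ in expectation, and also with high probability if $t\ge n\log n$.
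\end{theorem}

For weighted instances we work in the real RAM model, where arithmetic, $\lfloor\log_2(\cdot)\rfloor$, and drawing a uniform or exponential random variable take unit time. Theorem~\ref{thr:matching} needs only random integers.

\subsection{Our Technique}

We use the same charging principle as the constant-time $(\Delta+1)$-coloring data structure of Bhattacharya, Grandoni, Kulkarni, Liu and Solomon~\cite{BGKLS19}, which in turn builds on work on maximal matching~\cite{BGS15,Sol16}. It arranges the vertices in levels. A vertex that needs a new color either falls, by a deterministic and cheap operation, or rises and draws its color at random from a palette as large as the work involved. The analysis cuts time into \emph{epochs} and pays for an epoch with the updates that an oblivious adversary must spend before it hits the random choice.

For set cover, the analogous random choice is a \emph{pivot}: an element that pays for sets, which in turn cover other elements. If the pivot is uniform among $d$ elements and its deletion uncovers $O(d)$ elements, then the repair is paid for. Costs break this balance. Suppose that a set of cost $k$ contains $d\gg k$ elements, each of which also lies in a private set of cost $1$. It takes at least $k$ elements of positive dual value to make the large set tight, and deleting any of them destroys its tightness. The adversary therefore succeeds $k$ times too often.

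\smallskip
\noindent{\bf Our contribution:} We give up tight sets and use the randomized rule of Pitt~\cite{Pitt85} (see also~\cite{KY13}): an uncovered element buys one of its sets, with probability inversely proportional to the cost. Each set in the cover then depends on one pivot only. Three further ideas are needed.

First, we draw the pivots with a non-uniform distribution, chosen so that $x$ buys a set containing $y$ exactly as often as $y$ buys a set containing $x$. Of these two events, the one in which the pivot is deleted first creates work for us. The other creates none, and can happen only once to each deleted element. So each deletion uncovers at most one such element on average, whatever the costs are (Section~\ref{sec:broken}).

Second, Pitt's analysis fails if the lifetime of a purchase depends on what was bought. For instance, if cheap purchases are redrawn more often, then expensive ones accumulate. In~\cite{BGKLS19} the level changes are triggered by earlier random choices, which would introduce just this kind of bias. We too have deterministic falls and randomized rises, but let the rises follow a schedule that is fixed in advance. The schedule is the binary counter of Bentley and Saxe~\cite{BS80}, and it is the source of the factor $\log n$.

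Third, for Theorem~\ref{thr:whp} we run the same data structure on slightly inflated costs $c+c^2/\sigma$. For the right value of $\sigma$, the inflation keeps the upward fluctuations of our cost on the same scale as its natural downward fluctuations. The cost is then at most $f\cdot\OPT$ with constant probability, and repetition does the rest (Section~\ref{sec:whp}).

\smallskip
\noindent{\bf Closest earlier work:} Random pivots were used for dynamic set cover in~\cite{AAGPS19,AS21}, and rebuilding all the levels below a threshold appears in~\cite{AAGPS19,BHN19}. Blelloch and Brady~\cite{BB25} run the random greedy matching algorithm on batches of hyperedges, and pay for a matched hyperedge with the hyperedges deleted before it. Section~\ref{sec:broken} is a weighted form of that idea.

\subsection{Perspective}

Several basic problems with linear-time greedy algorithms, such as maximal matching~\cite{Sol16} and $(\Delta+1)$-coloring~\cite{BGKLS19}, can be maintained dynamically with no loss in quality and essentially no loss in time. Our results add weighted set cover to this list, up to logarithmic factors. In particular, Theorem~\ref{thr:main} gives a $2$-approximation in expectation for weighted vertex cover with polynomially bounded weights in $O(\log n)$ update time. Other recent work on weighted set cover~\cite{WC26a,WC26b} pursues a different goal, namely worst-case bounds on the number of changes to the cover.

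For maximal matching in hypergraphs, the bounds in~\cite{AS21} and in the parallel algorithms of~\cite{GT24,BB25} are at least quadratic in the rank. It may be possible to obtain $f\cdot\mathrm{polylog}\,n$ by adapting the graph algorithm of Behnezhad et al.~\cite{BDHSS19}, but we know of no such result in print. Theorem~\ref{thr:matching} improves on Theorem~\ref{th:old} when $f=\omega(\log n)$; for smaller $f$ and unit costs, Theorem~\ref{th:old} remains at least as good. We do not know whether the factor $\log n$ can be removed, or whether the ratio $f$ for general costs can be guaranteed with certainty.

\section{Our Algorithm}\label{sec:algo}

We assume $f\ge2$ and $n\ge 2$. An element that is deleted and inserted again is treated as a new element. We write $\cS_x$ for the list of sets that contain $x$.

\medskip
\noindent{\bf A hierarchy of pivots:} Let $L=\lceil\log_2 n\rceil$. Some live elements are \emph{pivots}. A pivot $p$ has a level in $\{0,\dots,L\}$ and holds a nonempty \emph{basket} $B(p)\subseteq\cS_p$. The cover $\cC$ is the union of the baskets, and a set in $\cC$ has the level of the pivot that holds it. Every live element $x$ stores a level $\ell(x)\in\{-1,0,\dots,L\}$ and a \emph{cursor} into the list $\cS_x$. If $\ell(x)\ge0$, it also stores a \emph{witness}, which is a set of $\cC$ that contains $x$. Level $-1$ is for elements that are temporarily uncovered.

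\medskip
\noindent{\bf The schedule:} Number the updates $\tau=1,2,\dots$, and let $j(\tau)$ be the largest $j\le L$ such that $2^j$ divides $\tau$. Let $\nxt(\tau)$ be the smallest $\tau'>\tau$ with $j(\tau')\ge j(\tau)$.

\medskip
\noindent{\bf Two rules:} A \emph{rule} gives each element $x$ a rate $\lambda(x)$ and says how a pivot fills its basket.
\begin{itemize}\itemsep0pt
\item \emph{Rule W} (for Theorems~\ref{thr:main} and~\ref{thr:whp}): $\lambda(x)=\sum_{S\in\cS_x}1/c(S)$. The basket of $p$ is a single set, which equals $S\in\cS_p$ with probability $1/(c(S)\lambda(p))$.
\item \emph{Rule M} (for Theorem~\ref{thr:matching}): $\lambda(x)=1$, and the basket of $p$ is all of $\cS_p$.
\end{itemize}

\noindent{\bf Handling the insertion of an element:} If update $\tau$ inserts $x$, we call $\settle(x)$ and then $\rebuild(j(\tau))$.

\medskip
\noindent{\bf Handling the deletion of an element:} If update $\tau$ deletes $x$, we discard $x$. If $x$ was a pivot, we remove all of $B(x)$ from $\cC$, and then call $\relocate(y)$ for every live $y$ whose witness was in $B(x)$. In either case we finish with $\rebuild(j(\tau))$.

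\medskip
\noindent{\bf $\settle(x)$:} We scan $\cS_x$. If it contains a set of $\cC$, then one of highest level becomes the witness of $x$, and $\ell(x)$ becomes its level. Otherwise $\ell(x)\leftarrow-1$. The cursor of $x$ is reset to the start of $\cS_x$.

\medskip
\noindent{\bf $\relocate(y)$:} We advance the cursor of $y$ until it points to a set of $\cC$ of level $\ell(y)$, and make this set the witness. If the cursor runs off the list, we call $\settle(y)$ and say that $y$ \emph{falls}.

\medskip
\noindent{\bf $\rebuild(j)$:} This subroutine, shown in Figure~\ref{fig:rebuild}, discards the levels up to $j$ and covers their elements anew. One iteration of its loop is called a \emph{step}. The elements handled in line 06, which include $p$ itself, are \emph{captured} in that step.

\begin{figure}[htbp]
\centerline{\framebox{\begin{minipage}{5.6in}
\begin{tabbing}
01. \ \= $U\leftarrow\{x:\ell(x)\le j\}$.\\
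02. \> Every pivot in $U$ ceases to be a pivot, and its basket is removed from $\cC$.\\
03. \> {\sc While} $U\ne\emptyset$:\\
04. \> \ \ \ \ \ \= Draw $p\in U$ with probability proportional to $\lambda(p)$. Make it a pivot of level $j$.\\
05. \> \> Fill $B(p)$ according to the rule, and add it to $\cC$.\\
06. \> \> {\sc For} each $y\in U$ that lies in a set of $B(p)$:\\
07. \> \> \ \ \ \ \ \= Make the first such set in $\cS_y$ the witness of $y$, and set $\ell(y)\leftarrow j$.\\
08. \> \> \> Reset the cursor of $y$, and remove $y$ from $U$.
\end{tabbing}
\end{minipage}}}
\caption{\label{fig:rebuild} $\rebuild(j)$.}
\end{figure}

The following lemma is proved in Appendix~\ref{app:ds}.

\begin{lemma}\label{lem:impl}
The algorithm can be implemented with $O(m+\log n)$ preprocessing time so that:
\begin{enumerate}\itemsep0pt
\item A call to $\settle$ takes $O(f)$ time, and so does the work of an update outside the three subroutines.
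\item Between two consecutive resets of the cursor of $y$, the calls to $\relocate(y)$ take $O(f)$ time in total.
\item A call to $\rebuild$ on $s$ elements takes $O(fs+\log n)$ time, plus the time to draw a random order of these elements. Under Rule M, the order takes $O(s)$ time. Under Rule W, it takes $O(s\log n)$ time. Alternatively, under Rule W the orders of all the rebuilds in $t$ updates take $O(Q+t\log(fCn))$ time in total, in expectation and with high probability, where $Q$ bounds the total number of elements ordered (in expectation or with high probability, respectively).
\end{enumerate}
\end{lemma}

\section{Analysis}

Fix a sequence of $t$ updates. Let $\del(x)$ be the index of the update that deletes $x$, or $\infty$ if there is none. Since the adversary is oblivious, these numbers are constants. We number the steps of all the rebuilds consecutively; there are at most $nt$ of them. The \emph{history} before a step consists of the pivots and baskets drawn in the earlier steps.

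\begin{invariant}\label{inv}
The baskets are pairwise disjoint, and the witness of a pivot lies in its own basket. For every live $x$, the value $\ell(x)$ is the highest level of a set of $\cC$ that contains $x$, or $-1$ if there is no such set. If $\ell(x)\ge 0$, then the witness of $x$ has level $\ell(x)$.
\end{invariant}

\begin{lemma}\label{lem:inv}
Invariant~\ref{inv} holds before and after every rebuild. A fall strictly decreases the level of the element, and $\cC$ is a cover at the end of every update.
\end{lemma}
\begin{proof}
A call to $\settle(x)$ establishes the invariant for $x$. When a pivot is deleted, only the elements that lose their witness are affected, and no other pivot is among them. Let $y$ be such an element. A set of level $\ell(y)$ can enter $\cC$ only in $\rebuild(\ell(y))$, which resets the cursor of $y$. Hence no set behind the cursor is in $\cC$ at level $\ell(y)$. So $\relocate(y)$ finds a witness at this level if one exists, and otherwise $\settle(y)$ assigns a lower level.

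After line 02 of $\rebuild(j)$, the invariant shows that $U$ is exactly the set of uncovered elements, and this stays true after each step. A new pivot is thus uncovered when it is drawn, so its basket is disjoint from $\cC$. The elements of $U$ end up at level $j$ and lie in no higher set of $\cC$. All other elements keep witnesses of level above $j$. Finally, $U$ includes all the elements of level $-1$.
\end{proof}

We need two properties of the schedule. The first says that the lifetime of a pivot does not depend on its basket.

\begin{lemma}\label{lem:schedule}
\begin{enumerate}\itemsep0pt
\item A pivot $p$ created in update $\tau$ keeps its basket until it is deleted or until the rebuild of update $\nxt(\tau)$, whichever comes first.
\item If $j(\tau)<L$, then every element involved in the rebuild of update $\tau$ has level less than $j(\tau)$ beforehand.
\end{enumerate}
\end{lemma}
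\begin{proof}
A pivot never loses its witness to a deletion of another element, so it stays at level $j(\tau)$. This gives the first claim. For the second, let $j=j(\tau)<L$. The number $\tau-2^j$ is a multiple of $2^{j+1}$. So it is either $0$ or the index of an update whose rebuild has level above $j$. In both cases $\cC$ had no set of level $j$ at that point. All rebuilds since then had level below $j$, so there is still no such set, and hence no element of level $j$.
\end{proof}

\subsection{Epochs}

An \emph{epoch} of an element $x$ begins whenever its cursor is reset, and lasts until the next reset, the deletion of $x$, or the end of the sequence. The level of $x$ is constant during an epoch. By Lemma~\ref{lem:impl}, each epoch accounts for $O(f)$ time, apart from the drawing of random orders. So our goal is to count the epochs.

\medskip
\noindent{\bf A classification of epochs:} An epoch is \emph{deterministic} if it is started by $\settle$, and \emph{random} if it is started by $\rebuild$. A random epoch is \emph{broken} if it ends with a fall. Let $X$ be the number of broken epochs.

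\begin{lemma}\label{lem:epochs}
The number of epochs is (deterministically) at most $(2L+2)(t+X)+t$.
\end{lemma}
\begin{proof}
There are at most $t/2^L\le t/n$ calls to $\rebuild(L)$, so there are at most $t$ random epochs of level $L$. We count the remaining epochs.

List the epochs of each element in order, and cut the list after every broken epoch. This produces at most $t+X$ pieces in total. Within a piece, a random epoch is never followed by a deterministic one, since it would then be broken. So a piece consists of deterministic epochs followed by random epochs. Consecutive deterministic epochs are separated by falls, so their levels strictly decrease and there are at most $L+2$ of them. The levels of the random epochs never decrease, and by Lemma~\ref{lem:schedule} those below $L$ strictly increase. There are thus at most $L$ of the latter.
\end{proof}

Note that the adversary may well know which pivot covers an element in a deterministic epoch, and may delete that pivot at once. Lemma~\ref{lem:epochs} shows that this does little harm. It remains to bound $X$.

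\subsection{Bounding the Number of Broken Epochs}\label{sec:broken}

Consider step $i$, and suppose that it takes place in update $\tau$. For elements $x$ and $y$, write
\[
x\prec_i y\qquad\text{if}\qquad \del(x)\le\nxt(\tau)\ \text{ and }\ \del(x)<\del(y).
\]
This relation is determined before the step is made. Let $p$ be the pivot of the step. Let $A_i$ be the number of captured elements $y$ with $p\prec_i y$, and let $D_i$ be the number of captured elements $y$ with $y\prec_i p$. The quantity $D_i$ plays the role of the duration of an epoch in~\cite{BGKLS19}. We set $A_i=D_i=0$ if there are fewer than $i$ steps.

\begin{lemma}\label{lem:AD}
Deterministically, $X\le\sum_i A_i$ and $\sum_i D_i\le t$.
\end{lemma}
\begin{proof}
Let $y$ be captured in step $i$ by the pivot $p$. The resulting epoch of $y$ ends no later than the rebuild of update $\nxt(\tau)$. It can end with a fall only if $y$ first loses its original witness, that is, only if $p$ is deleted during the epoch while $y$ is live. In that case $p\prec_i y$. This proves the first bound.

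Now suppose that $y\prec_i p$. By Lemma~\ref{lem:schedule}, the element $y$ keeps its witness and its level until it is deleted. (If $\del(y)=\nxt(\tau)$, the deletion precedes the rebuild of that update.) So $y$ takes part in no later rebuild, and step $i$ is the last step that captures it. Each deleted element is therefore counted in at most one $D_i$.
\end{proof}

\begin{lemma}\label{lem:symmetry}
Conditioned on any history before step $i$, the variables $A_i$ and $D_i$ have the same expectation.
\end{lemma}
\begin{proof}
The history determines $U$. Let $Z=\sum_{x\in U}\lambda(x)$. For distinct $x,y\in U$, let $q(x,y)$ be the probability that $x$ is the pivot and $y$ is captured. Under Rule W,
\[
q(x,y)=\frac{\lambda(x)}{Z}\sum_{S\in\cS_x\cap\cS_y}\frac{1}{c(S)\lambda(x)}=\frac1Z\sum_{S\in\cS_x\cap\cS_y}\frac1{c(S)}.
\]
Under Rule M, $q(x,y)$ is $1/Z$ if $\cS_x\cap\cS_y\ne\emptyset$, and $0$ otherwise. In both cases $q(x,y)=q(y,x)$. The two expectations are $\sum_{x\prec_i y}q(x,y)$ and $\sum_{x\prec_i y}q(y,x)$, so they are equal.
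\end{proof}

\begin{corollary}\label{cor:X}
We have $\E[X]\le t$. Moreover, for any $\delta>0$, we have $X\le 3t+4n\ln(1/\delta)$ with probability at least $1-2\delta$.
\end{corollary}
\begin{proof}
The first claim follows from Lemmas~\ref{lem:AD} and~\ref{lem:symmetry}. For the second, let $\mu_i$ be the common conditional expectation in Lemma~\ref{lem:symmetry}. Since $A_i,D_i\in[0,n]$, convexity gives, conditioned on the history,
\[
\E\big[e^{A_i/n}\big]\le e^{(e-1)\mu_i/n}\qquad\text{and}\qquad \E\big[e^{-D_i/n}\big]\le e^{-(1-1/e)\mu_i/n}.
\]
Hence $\exp\big(\sum_i(A_i-(e-1)\mu_i)/n\big)$ and $\exp\big(\sum_i((1-1/e)\mu_i-D_i)/n\big)$ have expectation at most $1$. By Markov's inequality, with probability at least $1-2\delta$ we have both
\[
\sum_iA_i\le(e-1)\sum_i\mu_i+n\ln\tfrac1\delta\qquad\text{and}\qquad(1-\tfrac1e)\sum_i\mu_i\le\sum_iD_i+n\ln\tfrac1\delta.
\]
Together with Lemma~\ref{lem:AD}, these give $X\le e\,t+(e+1)\,n\ln(1/\delta)$.
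\end{proof}

\subsection{Bounding the Update Time and the Expected Cost}

\begin{lemma}\label{lem:time}
The expected time for $t$ updates is $O(tf\log n)$ under Rule M. Under Rule W it is $O(t(f\log n+\log C))$ or $O(t(f\log n+\log^2 n))$, depending on how the orders are drawn. The same bounds hold with high probability if $t\ge n\log n$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:epochs} and Corollary~\ref{cor:X}, there are $O(t\log n)$ epochs in expectation, and $O((t+n\log n)\log n)$ with high probability. Each element ordered in a rebuild starts an epoch there. Now apply Lemma~\ref{lem:impl}.
\end{proof}

We turn to the cost of the cover after a fixed update $\tau^*$. Fix an optimal cover $\cO$ of the elements that are live at that time, and assign to each such element $x$ a set $S^*(x)\in\cO$ that contains it. Call a step \emph{current} if it takes place in an update $\tau$ with $\tau\le\tau^*<\nxt(\tau)$, and its pivot $p$ has $\del(p)>\tau^*$. By Lemma~\ref{lem:schedule}, the cover after update $\tau^*$ is the union of the baskets of the current steps. Whether a step is current is known once its pivot is drawn, \emph{before} its basket is filled.

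\begin{lemma}\label{lem:expected}
Under Rule W, the expected cost of $\cC$ after update $\tau^*$ is at most $f\cdot\OPT$.
\end{lemma}
\begin{proof}
If step $i$ is current and has pivot $p$, let $K_i$ be the cost of the set that it buys. Let $K_i^*$ equal $K_i$ if this set is $S^*(p)$, and $0$ otherwise. For all other steps let $K_i=K_i^*=0$. Condition on the history and on the pivot $p$, and suppose that the step is current. Then
\[
\E[K_i]=\sum_{S\in\cS_p}\frac{c(S)}{c(S)\lambda(p)}\le\frac{f}{\lambda(p)}\qquad\text{and}\qquad\E[K_i^*]=\frac1{\lambda(p)}.
\]
So $\E[\sum_iK_i]\le f\cdot\E[\sum_iK_i^*]$. The baskets of the current steps are disjoint, so $\sum_iK_i^*\le\OPT$ always.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thr:main}]
Use Rule W, and combine Lemmas~\ref{lem:inv},~\ref{lem:time} and~\ref{lem:expected}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thr:matching}]
Use Rule M, with vertices as sets and hyperedges as elements. The basket of a pivot consists of all its vertices. The baskets are disjoint, so the pivots form a matching. Every hyperedge has a witness in some basket, so the matching is maximal. The time bound is Lemma~\ref{lem:time}.
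\end{proof}

\section{Achieving the Ratio with High Probability}\label{sec:whp}

Let $\eta=10^{-4}$. For an element $x$, fix a cheapest set containing it, and let $c(x)$ be its cost.

\medskip
\noindent{\bf The copies:} For each power of two $\sigma$, we define an instance $I_\sigma$. It consists of the sets $S$ with $\eta\sigma/n<c(S)\le\sigma$ and the elements $x$ with $\eta\sigma/n<c(x)\le\sigma$. A set $S$ is given the inflated cost
\[
\hat c(S)=c(S)+c(S)^2/\sigma.
\]
An element of $I_\sigma$ retains all its sets of cost at most $\sigma$, and there is at least one. We run $\Theta(\log n)$ independent copies of our data structure on $I_\sigma$, using Rule W with the costs $\hat c$. Each copy receives, and numbers, only the updates that concern $I_\sigma$. Its input is therefore still oblivious.

\medskip
\noindent{\bf The output:} Let $c_{\rm top}$ be the largest $c(x)$ over the live elements; if there are none, we output the empty cover. Consider a copy with $50\,c_{\rm top}\le\sigma<100\,n\,c_{\rm top}$, and let $\cC$ be its cover. Every live element outside $I_\sigma$ has $c(x)\le\eta\sigma/n$. Adding the cheapest sets of these elements to $\cC$ yields a cover of all the live elements, which we call the \emph{candidate} of the copy. Its true cost is at most the \emph{estimate} $c(\cC)+\eta\sigma$. We output the candidate with the smallest estimate.

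\medskip
Fix an update $\tau^*$, and let $\cO$ and $S^*(\cdot)$ be as before, for the original instance and costs. Put
\[
s=\Big(\sum_{S\in\cO}c(S)^2\Big)^{1/2},
\]
and let $\sigma$ be the power of two with $50s\le\sigma<100s$. Since $c_{\rm top}\le s\le\OPT\le n\,c_{\rm top}$, this $\sigma$ is among those considered. Every set of $\cO$ has cost at most $\sigma$, so $S^*(x)$ belongs to $I_\sigma$ whenever $x$ does. We study one copy on $I_\sigma$. Its current steps are defined with respect to the last update that it received up to $\tau^*$.

\medskip
\noindent{\bf Budgets and races:} We generate the random choices of this copy in a way that suits the analysis. At the start, each $S\in\cO$ draws an independent exponential \emph{budget} $\beta_S$ with mean $\hat c(S)$. All pivots, and the baskets of the steps that are not current, are drawn as usual. In a current step with pivot $p$, the sets of $p$ hold a race. The clock of $S^*(p)$ is the unspent part of its budget. Each other set $S$ of $p$ draws a fresh exponential clock with mean $\hat c(S)$. The set with the smallest clock is bought. The value of this clock is the \emph{length} of the race, and it is subtracted from the budget of $S^*(p)$.

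If $S^*(p)$ is bought, then it stays in the cover until $\tau^*$. No later pivot up to that time lies in it, so its budget is not used again. Otherwise, by memorylessness, its unspent budget is again exponential with the same mean, independently of the outcomes so far and of the other unspent budgets. Thus each race is between independent exponential clocks with means $\hat c(S)$, and its winner is distributed as Rule W prescribes.

Let $Y$ be the total length of the races. Let $K$ be the total original cost of the sets bought in races that $S^*(p)$ did not win. The remaining races buy distinct members of $\cO$, and no budget is overspent. Hence
\begin{equation}\label{eq:basic}
c(\cC)\le\OPT+K\qquad\text{and}\qquad Y\le\sum_{S\in\cO}\beta_S.
\end{equation}

\begin{lemma}\label{lem:upper}
Conditioned on any values of the budgets, $K\le(f-1)Y+\eta\sigma$ with probability at least $1-e^{-\eta}$.
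\end{lemma}
\begin{proof}
Condition on the budgets and on everything up to and including the choice of the pivot $p$ in a current step. Let $b$ be the unspent budget of $S^*(p)$. Let $\mathcal R$ consist of the other sets of $p$, so $|\mathcal R|\le f-1$. Put $r=\sum_{S\in\mathcal R}1/\hat c(S)$ and $\alpha=r+(f-1)/\sigma$. Let $\kappa$ and $y$ be the contributions of this race to $K$ and $Y$. A set $S\in\mathcal R$ wins at time $u<b$ with density $e^{-ru}/\hat c(S)$, and $S^*(p)$ wins at time $b$ with probability $e^{-rb}$. Therefore
\[
\E\Big[e^{(\kappa-(f-1)y)/\sigma}\Big]=\sum_{S\in\mathcal R}\frac{e^{c(S)/\sigma}}{\hat c(S)}\int_0^be^{-\alpha u}\,du+e^{-\alpha b}.
\]
As $e^z\le1+z+z^2$ for $z\in[0,1]$, we have $e^{c(S)/\sigma}\le1+\hat c(S)/\sigma$. So the sum over $\mathcal R$ is at most $\alpha$, and the expectation is at most $1$. Multiplying over the races gives $\E[e^{(K-(f-1)Y)/\sigma}]\le1$, and Markov's inequality completes the proof.
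\end{proof}

\begin{lemma}\label{lem:lower}
With probability at least $1/144$, we have $\sum_{S\in\cO}\beta_S\le\OPT-s/20$.
\end{lemma}
\begin{proof}
Let $W=\sum_{S\in\cO}(\hat c(S)-\beta_S)$. It has mean $0$ and variance $v=\sum_{S\in\cO}\hat c(S)^2\ge s^2$. An exponential variable of mean $1$ has fourth central moment $9$, so
\[
\E[W^4]=3v^2+6\sum_{S\in\cO}\hat c(S)^4\le9v^2.
\]
H\"older's inequality gives $v\le(\E|W|)^{2/3}(\E[W^4])^{1/3}$, and hence $\E|W|\ge\sqrt v/3$. Thus $W^+=\max(W,0)$ has mean at least $\sqrt v/6$ and second moment at most $v$. By the Paley--Zygmund inequality, $W\ge\sqrt v/12\ge s/12$ with probability at least $\frac14\cdot\frac1{36}$. In that event,
\[
\sum_{S\in\cO}\beta_S=\OPT+\frac{s^2}\sigma-W\le\OPT+\frac s{50}-\frac s{12}\le\OPT-\frac s{20}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thr:whp}]
The event of Lemma~\ref{lem:lower} depends only on the budgets. So the events of Lemmas~\ref{lem:upper} and~\ref{lem:lower} occur together with probability at least $(1-e^{-\eta})/144$, an absolute constant. In that case, by~(\ref{eq:basic}), the estimate of the copy is at most
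\[
\OPT+(f-1)\Big(\OPT-\frac s{20}\Big)+2\eta\sigma\ \le\ f\cdot\OPT-\frac s{20}+\frac s{50}\ \le\ f\cdot\OPT.
\]
The $\Theta(\log n)$ copies on $I_\sigma$ are independent, so with high probability this holds for one of them. The cover that we output costs no more than the smallest estimate.

Each element and each set belongs to $O(\log n)$ instances $I_\sigma$, so an update is passed to $O(\log^2n)$ copies. Within one instance, the ratio between any two costs is $O(n)$. By Lemma~\ref{lem:time}, each copy therefore takes $O(f\log n)$ expected amortized time per update that it receives. The remaining bookkeeping takes $O(f+\log^2 n)$ time per update and is described in Appendix~\ref{app:ds}.
\end{proof}

\appendix

\section{Data Structures}\label{app:ds}

\subsection{Proof of Lemma~\ref{lem:impl}}

Each set records whether it is in $\cC$. If it is, it also records its level, the number of the step that bought it, and a doubly linked list of the elements whose witness it is. Each level has a doubly linked list of its elements. An element stores its rate and pointers to its positions in these lists, and a deletion comes with a pointer to the element. Initialization takes $O(m+L)$ time, and the first claim is immediate.

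For the second claim, note that a successful call to $\relocate(y)$ leaves the cursor on the new witness. The next call happens only after this set has left $\cC$, and so it advances the cursor. Between two resets there are thus at most $f+1$ calls, and the cursor moves at most $f$ times.

For the third claim, the level lists give us $U$ in $O(s+L)$ time, and line 02 takes $O(fs)$ time. Give each $x\in U$ an independent exponential key $T_x$ with rate $\lambda(x)$, and go through $U$ in increasing order of keys. When we reach $x$, we scan $\cS_x$. If no set of it is in $\cC$, then $x$ becomes a pivot. Otherwise $x$ is captured by the earliest step that bought one of its sets. This takes $O(f)$ time per element. By memorylessness, the next pivot is always distributed among the uncovered elements in proportion to the rates, so this implements Figure~\ref{fig:rebuild}.

Only the order of the keys matters. Under Rule M it is a uniformly random permutation, drawn in $O(s)$ time. Under Rule W we can sort the keys in $O(s\log n)$ time, or proceed as follows.

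Regard $T_x$ as the first point of a Poisson process of rate $\lambda(x)$. Let $i_x=\lfloor\log_2T_x\rfloor$, and generate the number $N_x\ge1$ of points of this process in $[2^{i_x},2^{i_x+1})$. Given all the pairs $(i_x,N_x)$, these points are independent and uniform in their intervals. So we may put $N_x$ tokens for $x$ into bucket $i_x$, shuffle each bucket uniformly, and order the elements by their first tokens. The time is linear in the number of tokens plus the range of the bucket indices.

The number $N_x-1$ is at most the number of points in $(T_x,2T_x]$, which is at least $k$ with probability exactly $2^{-k}$. These bounds are independent over all elements and rebuilds. Next, all rates lie in $[1/C,f]$. By a union bound, all keys of a rebuild lie in $[2^{-k}/(fn),\,2^kCn]$ except with probability $2^{1-k}$, whatever happened earlier. So the range of the indices is $O(\log(fCn))$ plus a term with a geometric tail. Summing over all rebuilds gives $O(Q+t\log(fCn))$ in expectation. By the Chernoff bound for variables with geometric tails, the same holds with high probability. \qed

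\subsection{Bookkeeping for Theorem~\ref{thr:whp}}

In preprocessing we sort the sets by cost and create the copies for each $\sigma$ whose instance contains a set. There are $O(m\log n)$ such values, so this takes $O(m\log m+m\log^3n)$ time. Each set keeps an array of pointers to its $O(\log n)$ instances and to its records in their copies. An element reaches its copies through its cheapest set.

Each copy maintains the original cost of its cover. Each set counts the live elements that have it as their fixed cheapest set, and the sets with a positive count are kept in a search tree ordered by cost. This tree yields $c_{\rm top}$. The set attaining $c_{\rm top}$ belongs to every instance considered for the output, so the smallest estimate is found in $O(\log^2n)$ time. A set is in the output if it is in the cover of the chosen copy, or if it has a positive count and cost at most $\eta\sigma/n$. This can be tested in $O(1)$ time. To list the output, we list the cover of the copy and the corresponding prefix of the search tree.

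\end{document}
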